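\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Mol}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\sel}{\mathfrak s}
\newcommand{\nin}{n_{\rm in}}
\newcommand{\Tk}{T_{\rm kin}}
\newcommand{\dif}{\,\mathrm d}

\begin{document}

\title[The quasilinear MMT equation up to time $\Tk^{3/4}$]{Wave Kinetic Theory for the Quasilinear MMT Equation up to Time $\Tk^{3/4}$}
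\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the one-dimensional Majda--McLaughlin--Tabak equation
\[
i\partial_tu+2\pi|\nabla|^\sigma u+\lambda^2|\nabla|^\beta\big[\,\big||\nabla|^\beta u\big|^2|\nabla|^\beta u\big]=0
\]
on a torus of length $L$, with Gaussian data and $\alpha=\lambda^2L^{-1}=L^{-\gamma}$. For all $\sigma\in(0,1)\cup(1,2]$, $0\le\beta<\sigma/2$ and $0<\gamma<1$, we prove that with high probability the solution stays smooth up to time $L^{-\epsilon}\min\{L,\alpha^{-3/2}\}$, and that its second moments follow the first-order expansion of the wave kinetic equation. The previous result required $\beta<\sigma/4$ and stopped at or before $\alpha^{-4/3}$, where a family of one-dimensional Feynman diagrams begins to diverge.

We pass this threshold by ordering all interactions in time, which exposes a cancellation in closed rings of interactions with small frequency transfer. The derivative loss is handled by inverting the linearized flow symplectically at low frequencies and decoupling it at high frequencies.
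\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wave kinetic theory describes the statistics of a large system of weakly interacting waves. For a cubic nonlinearity of strength $\alpha$, it predicts that the energy spectrum changes on the time scale $\Tk\sim\alpha^{-2}$ and follows a wave kinetic equation. For the cubic Schr\"odinger equation in dimension at least three, this is a theorem of Deng and Hani \cite{DH23a,DH23b}.

Much less is known in one dimension. The available results for four-wave systems \cite{Vas25,Wu25,DIP25,VW26,Lu26} stop at or before $\alpha^{-4/3}\sim\Tk^{2/3}$. Deng, Ionescu and Pusateri \cite{DIP25} found a family of Feynman diagrams, the ``broken chains'', that diverge after this time. They saw no apparent cancellation among them and left the matter open. Quasilinear equations present a second difficulty, since iterating the Duhamel formula loses derivatives.

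We go beyond $\Tk^{2/3}$ for the model of Majda, McLaughlin and Tabak \cite{MMT97},
\begin{equation}\tag{MMT}\label{MMT}
i\partial_tu+2\pi|\nabla|^\sigma u+\lambda^2|\nabla|^\beta\big[\,\big||\nabla|^\beta u\big|^2|\nabla|^\beta u\big]=0,\qquad u(0)=u_{\rm in},
\end{equation}
on $\mathbb T_L=\R/L\Z$. Here $|\nabla|^s$ multiplies $e^{2\pi ikx}$ by $|k|^s$, and $|\nabla|^0$ is the identity. Put $\alpha=\lambda^2L^{-1}$ and $\Tk=\alpha^{-2}/2$. The associated kinetic equation is
\begin{equation}\tag{WKE}\label{WKE}
\partial_tn=\cK(n),\qquad \cK(\phi)(k)=\int_{\R^2}B^2\,W_\phi\,\boldsymbol\delta(\Omega^0)\dif k_1\dif k_3,
\end{equation}
where $k_2=k_1+k_3-k$, $\phi_j=\phi(k_j)$, and
\begin{gather*}
B=|k_1|^\beta|k_2|^\beta|k_3|^\beta|k|^\beta,\qquad \Omega^0=|k_1|^\sigma-|k_2|^\sigma+|k_3|^\sigma-|k|^\sigma,\\
W_\phi=\phi_1\phi_2\big(\phi_3-\phi(k)\big)+\phi(k)\phi_3\big(\phi_1-\phi_2\big).
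\end{gather*}
The delta function is resolved in $k_1$ for fixed $k_3\ne k$. If $\sigma>1$, all resonances are trivial and $\cK=0$.

\subsection{Statement of the results}
We write $\widehat u(k)=\int_{\mathbb T_L}u(x)e^{-2\pi ikx}\dif x$ for $k\in\Z_L=L^{-1}\Z$, and take
\[
u_{\rm in}(x)=\frac1L\sum_{k\in\Z_L}\sqrt{\nin(k)}\,g_k\,e^{2\pi ikx}.
\]
Here $\nin\ge0$ is a Schwartz function and the $g_k$ are independent standard complex Gaussians.

\begin{theorem}\label{thm1}
Let $\sigma\in(0,1)\cup(1,2]$, $0\le\beta<\sigma/2$, and $\alpha=L^{-\gamma}$ with $0<\gamma<1$. Let $0<\epsilon<\gamma/4$ and set
\[
T=L^{-\epsilon}\min\{L,\alpha^{-3/2}\},\qquad
\kappa=\begin{cases}0,&\sigma<1,\\ \alpha^{1/(\sigma-2\beta)},&\sigma>1.\end{cases}
\]
There is $\delta>0$ such that, for all large $L$, the following holds for an event $E$ of probability at least $1-L^{-40}$.
\begin{enumerate}
\item On $E$, equation \eqref{MMT} has a unique smooth solution on $[0,T]$, and
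\[
\sup_{t\le T}\|u(t)\|_{H^{10}}\le L^\epsilon,\qquad \sup_{t\le T}\sum_{j=0}^2\|\partial_x^ju(t)\|_\infty\le L^{-1/2+\epsilon}.
\]
\item For $L^\epsilon\le t\le T$,
\begin{equation}\label{app}
\E\big[1_E|\widehat u(t,k)|^2\big]=\nin(k)+\frac t{\Tk}\big(\cK(\nin)(k)+\mathcal R(t,k)\big),
\end{equation}
where
\begin{equation}\label{err}
\sup_k|\mathcal R(t,k)|\le L^{-\delta}(1+t\kappa^2),\qquad \frac1L\sum_k|\mathcal R(t,k)|\le L^{-\delta}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The closest earlier result is due to L\"u \cite[Theorem 1.1]{Lu26}. It gives (1), and (2) with a uniform error, for $0<\beta<\sigma/4$ and small $\gamma$, up to time
\[
L^{-\epsilon}\min\big\{L,\ L^{(1+\gamma)(1+2\beta)/2},\ \alpha^{-4/3},\ \kappa^{-2}\big\}.
\]
Theorem \ref{thm1} contains this result. It raises the exponent $4/3$ to $3/2$, doubles the range of $\beta$, and removes the second and fourth restrictions on the lifespan. The time scale is also new in the semilinear case $\beta=0$.
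\item The factor $1+t\kappa^2$ is bounded on $[0,T]$ if $\sigma-2\beta\le4/3$, in particular if $\sigma<1$. It is always bounded on the interval treated in \cite{Lu26}. In the remaining range we prove that $\mathcal R$ is small on average in $k$, but not uniformly.
\item We do not reach $\Tk$. Heuristically, the nonlinear frequency shift drifts by $\alpha\cdot\alpha^2t$. Our time-independent renormalization should therefore be off by a phase of order one at $t\sim\alpha^{-3/2}$.
\end{enumerate}
\end{remark}

The proof has a probabilistic part and a deterministic part. Put $U=L^{1/2}u$, $M=|\nabla|^\beta$ and $\omega=2\pi|\nabla|^\sigma$. Fix a smooth $\psi:\R\to[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For a small $\eta>0$, define
\[
D_0=L^\eta,\qquad n_0(k)=\psi(k/D_0)^2\nin(k),\qquad \mu=\frac1L\sum_k|k|^{2\beta}n_0(k).
\]
Then \eqref{MMT} reads
\begin{equation}\label{ren}
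\partial_tU=i\cA U+i\alpha\cN(U),\qquad \cA=\omega+2\alpha\mu M^2,\quad \cN(U)=M(|MU|^2MU)-2\mu M^2U.
\end{equation}
Let $U(y)=\sum_{n\ge0}y^nU^{(n)}$ be the formal power series in a real parameter $y$ that solves
\begin{equation}\label{formal}
\partial_tU=i\cA U+iy\alpha\cN(U)
\end{equation}
with the truncated datum $L^{1/2}\psi(|\nabla|/D_0)$-projection of $u_{\rm in}$, that is, with $\widehat U(0,k)=L^{1/2}\psi(k/D_0)\widehat u_{\rm in}(k)$. The iterate $U^{(n)}$ is a polynomial of degree at most $2n+1$ in the datum, and has frequencies $|k|\le(2n+1)D_0$. We set $V=\sum_{n\le N}U^{(n)}$.

\begin{theorem}\label{thm2}
Under the assumptions of Theorem \ref{thm1}, let $\eta$ be small in terms of $\sigma,\beta,\epsilon$. Then, for each fixed $n$,
\[
\sup_{t\le T}\sup_k\,L^{-1}\E|\widehat{U^{(n)}}(t,k)|^2\lesssim L^{-\epsilon n}.
\]
For each fixed $N\ge10/\epsilon$, \eqref{app} and \eqref{err} hold with $L^{-1}\E|\widehat V(t,k)|^2$ on the left of \eqref{app}.
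\end{theorem}

Thus, for \eqref{MMT}, any divergence of single diagrams before time $T$ cancels in the sum. For the deterministic part, let $\Pi_R$ be the projection onto $|k|\le R$, and consider
\begin{equation}\label{gal}
\partial_tU=i\omega U+i\alpha\Pi_RM(|MU|^2MU),\qquad U=\Pi_RU.
\end{equation}
This finite-dimensional system conserves $\|U\|_2$, so its solutions are global.

\begin{theorem}\label{thm3}
Let $0\le2\beta<\sigma\le2$, and let $s=(j+\frac12)\sigma\ge4$ with $j\in\mathbb N$. There is $C_s=C(s,\sigma,\beta)$ such that, for all $L,R\ge1$ and $0<\alpha\le1$, solutions of \eqref{gal} satisfy
\[
\sup_{[0,t]}\|U\|_{H^s}\le C_s\|U(0)\|_{H^s}+C_s\Big(2+t+\sup_{[0,t]}\|U\|_{H^4}\Big)^{C_s}.
\]
\end{theorem}

\subsection{Further relevant literature}
In higher dimensions, the kinetic equation was justified on short time scales in \cite{BGHS21,CG25,DH21}, and on the kinetic scale in \cite{DH23a,DH23b}. Time correlations in equilibrium were treated earlier by Lukkarinen and Spohn \cite{LS11}.

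In one dimension, Vassilev \cite{Vas25} reached $\alpha^{-5/4}$ for \eqref{MMT} with $\beta=0$. Deng, Ionescu and Pusateri \cite{DIP22,DIP25} constructed random gravity water waves up to $\alpha^{-4/3}$, and noted that their method gives the same time for $\beta=0$. Wu \cite{Wu25} and Vassilev and Wu \cite{VW26} treated the $\beta$-FPUT chain, the latter up to $\Tk^{2/3}$. L\"u \cite{Lu26} treated \eqref{MMT} with $\beta>0$. The deterministic local theory of \eqref{MMT} on the torus is studied in \cite{PPW26}.

\subsection{Ideas of proof}
\subsubsection{Propagation of randomness}
We use the molecules of \cite{DH23a} and the cutting operation of \cite{DH23b,DIP25}. As in \cite{Lu26}, the decision to cut depends on the transfer of both frequency and phase. We also order all atoms in time, as in \cite{LS11}. The weight of a molecule is then a product of local factors, a structure familiar from classical field theory \cite{MSR73,RSSS23}.

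The goal is to gain $T^{-1/3}$ per atom. We cut each atom that violates the corresponding two-vector count. The only components that can still be too large are closed rings of cut atoms. Causality gives each cut atom an emitting half and a receiving half, and the new point is the following dichotomy.
\begin{enumerate}
\item If a ring has one emitter, its earliest interaction can be attached through either of two bonds. The two terms combine into a small difference $n_0(k)-n_0(k')$.
\item If a ring has several emitters, one of them lies outside a spanning tree defined by the time order. The sum over its transfer pays for the ring.
\end{enumerate}
The first case extends the cancellation of irregular chains \cite{DH23a} to rings of any length, with arbitrary subdiagrams attached. It reflects the unitarity of evolution in a real potential, and is analogous to loop cancellation in Fermi systems \cite{NM98}.

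\subsubsection{Energy estimate}
A polynomial bound on high Sobolev norms is enough for us. We obtain it from energies built on time derivatives, following Planchon, Tzvetkov and Visciglia \cite{PTV17}. No analysis of resonances is needed.

\subsubsection{Bootstrap argument}
As in \cite{Lu26}, we compare the solution with $V$, and use two frequency scales together with the finite propagation of frequencies in the expansion. At low frequencies, we bound the linearized flow by differentiating the iterates with respect to the datum, and we invert it using the symplectic form. At high frequencies, we decouple $w$ from $\bar w$ to high order, in the manner of Taylor \cite{Tay75}. This needs only $2\beta<\sigma$.

\subsection{Organization of the paper}
Section \ref{sec:pre} fixes notation, and Section \ref{sec:exp} sets up the expansion. Sections \ref{sec:est}--\ref{sec:alg} bound it. Section \ref{sec:lin} treats the linearized equation. Theorems \ref{thm2}, \ref{thm3} and \ref{thm1} are proved in Sections \ref{sec:kin}, \ref{sec:energy} and \ref{sec:main}.

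\section{Preliminaries}\label{sec:pre}

\subsection{Parameters}
We put
\[
c_*=\sigma/2-\beta>0,\qquad \rho=L^{-\epsilon/2},\qquad D_1=L^{\epsilon/100}.
\]
The exponent $\eta$ is chosen first, small in terms of $\sigma,\beta,\epsilon$. In particular $D_0^6\le D_1^{c_*}$. Then $N$ is chosen, and finally $L$ is taken large. Implicit constants may depend on $\nin$ and on all fixed parameters, including $N$ and the order of an iterate. They never depend on $L,R,t,k$.

\subsection{Function spaces}
We set $\|F\|_{H^s}^2=L^{-1}\sum_k\langle k\rangle^{2s}|\widehat F(k)|^2$. Uniformly in $L\ge1$, we have $L^{-1}\sum_k|\widehat F(k)|\lesssim\|F\|_{H^1}$, and $H^1$ is an algebra. We use Bernstein's inequality $\||\nabla|^sF\|_\infty\lesssim D^s\|F\|_\infty$ for $s\ge0$ and $F=\Pi_DF$. We write $\langle\cdot,\cdot\rangle$ for the $L^2$ inner product and $(\cdot,\cdot)$ for its real part.

\subsection{Gaussian variables}
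We use two standard facts \cite{Jan97}. By Isserlis' theorem, the expectation of a product of independent circular Gaussians and their conjugates is the sum, over all matchings of unconjugated with conjugated factors, of the product of covariances. By hypercontractivity, a Gaussian polynomial $X$ of degree $d$ with values in a Hilbert space satisfies $\|X\|_{L^p}\le(p-1)^{d/2}\|X\|_{L^2}$ for $p\ge2$.

\section{Molecule Expansions}\label{sec:exp}

\subsection{First reductions}
The symbol of $\cA$ is $2\pi f$, where
\[
f(k)=|k|^\sigma+\pi^{-1}\alpha\mu|k|^{2\beta},\qquad 0\le\mu\lesssim1.
\]
Write $U=L^{-1/2}\sum_ka_k(t)e^{2\pi i(kx+tf(k))}$, so that $\|U\|_2=\|a\|_{\ell^2}$, and define $a^{(n)}$ from $U^{(n)}$ in the same way. Equation \eqref{formal} becomes $\dot a_k=iy\alpha\,\partial_{\bar a_k}H_t(a)$, with
\begin{equation}\label{ham}
H_t=\frac1{2L}\sum_{k_1-k_2+k_3-k_4=0}Be^{2\pi it\Omega}\Big(a_{k_1}\bar a_{k_2}a_{k_3}\bar a_{k_4}-\sum_{\substack{p\in\{1,3\}\\q\in\{2,4\}}}1_{k_p=k_q}n_0(k_p)\,a_{k_{4-p}}\bar a_{k_{6-q}}\Big).
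\end{equation}
Here $B=\prod_j|k_j|^\beta$ and $\Omega=f(k_1)-f(k_2)+f(k_3)-f(k_4)$. The four subtracted terms add up to $2\mu\sum_k|k|^{2\beta}|a_k|^2$.

Keeping $f$ and $H_t$ fixed, we allow slightly more general data. The $a_k(0)$ will be independent circular Gaussians with variances $\nu(k)$, where
\begin{equation}\label{nu}
|\nu-n_0|\le L^{-1},\qquad \nu(k)=0\ \text{ for }|k|>2D_1.
\end{equation}

\subsection{The molecules}
\begin{definition}
A \emph{molecule} $\Mol$ of order $n$ has \emph{atoms} $0,1,\dots,n$. The atom $0$ is the \emph{root} and has two legs, with signs $+,-$. Every other atom has four numbered legs, with signs $+,-,+,-$. The legs of sign $+$ are matched bijectively with those of sign $-$, and the matched pairs are the \emph{bonds}. A bond from an atom to itself is a \emph{loop}. The sign of a leg is denoted by $\zeta$.

A \emph{selection} $\sel$ chooses, for each $v\ge1$, a leg $\sel_v$ of $v$ whose bond ends at an atom $v'<v$. That bond is called \emph{selected}. Starting from $v$ and following the selections, we arrive at a leg of the root. We let $|\sel|_+$ be the number of atoms that lead to the leg $+$.

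A \emph{$k$-decoration} assigns $k_e\in\Z_L$ to each bond $e$, and hence to each leg, so that both root legs carry $k$ and $\sum\zeta k_e=0$ at every atom. For $v\ge1$ we put $\Omega_v=\sum\zeta f(k_e)$ and $B_v=\prod|k_e|^\beta$, taken over the legs of $v$.
\end{definition}

We only consider molecules that admit a selection. They are connected and have at most one loop at each atom. For a decorated molecule of order $n\ge1$, set
\[
\mathfrak w(\sel)=\prod_{v=1}^n\big(-i\zeta(\sel_v)\big)\prod_{e\text{ not selected}}\nu_e,\qquad
\nu_e=\begin{cases}\nu(k_e)-n_0(k_e),&e\text{ a loop},\\ \nu(k_e),&\text{otherwise},\end{cases}
\]
and
\[
I(t)=\int_{t>t_1>\dots>t_n>0}e^{2\pi i\sum_vt_v\Omega_v}\dif t_1\cdots\dif t_n.
\]

\begin{lemma}\label{lem:formula}
For $n=j+j'\ge1$,
\begin{equation}\label{formula}
\E\,a_k^{(j)}(t)\overline{a_k^{(j')}(t)}=\Big(\frac\alpha{2L}\Big)^n\sum_\Mol\ \sum_{k\text{-decorations}}I(t)\prod_{v=1}^nB_v\sum_{|\sel|_+=j}\mathfrak w(\sel).
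\end{equation}
Only decorations with all $|k_e|\le D:=(4n+2)D_1$ contribute.
\end{lemma}

\begin{proof}
Let $X_t=i\sum_k(\partial_{\bar a_k}H_t\,\partial_{a_k}-\partial_{a_k}H_t\,\partial_{\bar a_k})$. For a polynomial $G$ in $a,\bar a$, we have $\frac{\mathrm d}{\mathrm dt}G(a(t))=y\alpha(X_tG)(a(t))$. Iterating,
\[
a_k^{(j)}(t)=\alpha^j\int_{t>t_1>\dots>t_j>0}(X_{t_j}\cdots X_{t_1}a_k)(a(0))\dif t_1\cdots\dif t_j,
\]
and likewise for the conjugate. Multiply the two formulas and order all the times. The product is $\alpha^n$ times the integral of those terms of $X_{t_n}\cdots X_{t_1}(a_k\bar a_k)$ in which exactly $j$ derivations act on descendants of the factor $a_k$.

Represent factors $a$ and $\bar a$ by legs of signs $+$ and $-$. The derivation $X_{t_v}$ adds the atom $v$. It joins one leg $\sel_v$ of $v$ to an unmatched leg of opposite sign at an atom $v'<v$, with coefficient $-i\zeta(\sel_v)$. Isserlis' theorem then matches the remaining legs, with weight $\nu$ per bond. For the quartic part of \eqref{ham}, each pair $(\Mol,\sel)$ arises exactly once. Each subtracted term in \eqref{ham} reproduces a loop with weight $-n_0$. This gives \eqref{formula}.

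Finally, the frequency of a selected bond is a signed sum of at most $2n+1$ frequencies of unselected bonds. These are at most $2D_1$ in size.
\end{proof}

In \eqref{formula}, neither $I(t)$ nor the $B_v$ depend on $\sel$. We may therefore sum over selections before taking absolute values.

\subsection{Statement of main estimates}
\begin{proposition}\label{prop:couple}
Assume \eqref{nu}. For $0\le t\le T$ and all $k$, we have $|\E\,a_k^{(j)}(t)\overline{a_k^{(j')}(t)}|\lesssim\rho^{j+j'}$.
\end{proposition}

\begin{proposition}\label{prop:higher}
Let $\nu=n_0$ and $S_n(t,k)=\sum_{j+j'=n}\E\,a_k^{(j)}(t)\overline{a_k^{(j')}(t)}$. For $n\ge3$ and $L^\epsilon\le t\le T$,
\[
\sup_k|S_n(t,k)|\lesssim L^{-\epsilon/4}\alpha^2t\,(1+t\kappa^2),\qquad \frac1L\sum_k|S_n(t,k)|\lesssim L^{-\epsilon/4}\alpha^2t.
\]
\end{proposition}

\section{Counting and Integral Estimates}\label{sec:est}

In Sections \ref{sec:est}--\ref{sec:alg} we fix $n\ge1$ and a time scale $L^\epsilon\le\tau\le T$, and assume $t\le\tau$. We put $\theta=\tau^{-1/3}$. Note that $\kappa\le\alpha^{1/2}\le\theta$ and $L^{-1}\le\theta^3$.

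\subsection{The counting estimates}
Give each frequency the \emph{label} $p(k)=(k,\lfloor\tau f(k)\rfloor)\in\Z_L\times\Z$. Let $\Sigma=\{p(k):|k|\le D\}$ and
\[
r(z)=L^{-1}\#\{(p_1,p_2)\in\Sigma^2:p_1-p_2=z\},\qquad K=C_1D^4\log L,
\]
where $C_1$ is a large constant. For large $L$ we have $K\theta<1\le r(0)$.

\begin{lemma}\label{lem:count}
Let $z=(h,j)\in\Z_L\times\Z$, and let the $p_i$ range over $\Sigma$.
\begin{enumerate}
\item $r(z)\le K$. If $r(z)>K\theta$, then $r(z)\le K(1+\tau|h|)^{-1}$, and hence $|h|\le\theta^2$.
\item $\#\{p_1+p_2=z\}\le KL\theta$.
\item $\#\{p_1-p_2+p_3=z\}\le KL^2\theta^2\min\{1,\theta(1+\tau\kappa^2)\}$.
\item $\sum_{z'}r(z')^2\le KL\theta^3$, and $\#\{p_1-p_2+p_3-p_4=z\}\le KL^3\theta^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J_0=\{|k|\le C_0\kappa\}$ and $J=[-D,D]\setminus J_0$, with $C_0$ a large constant. On $J$, the derivative $f'(k)$ has the sign of $k$ and $f''$ has the sign of $\sigma-1$. Moreover $|f'|\gtrsim|k|^{\sigma-1}$ and $|f''|\gtrsim|k|^{\sigma-2}$. For $\sigma<1$ this holds because both terms of $f$ are nondecreasing and concave on $(0,\infty)$. For $\sigma>1$ it holds because $\alpha|k|^{2\beta}\le C_0^{-2c_*}|k|^\sigma$ on $J$. Treating equal and opposite signs separately, we obtain
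\begin{equation}\label{nondeg}
|f'(x)-f'(x')|\gtrsim D^{-2}|x-x'|,\qquad |f''(x)+f''(x')|\gtrsim D^{-2}\qquad(x,x'\in J).
\end{equation}

Let $r^\circ$ be the part of $r$ with both frequencies in $J$. If $h\ne0$, the set where $x,x+h\in J$ is a union of at most four intervals. On each of them, $f(x+h)-f(x)$ has derivative $\gtrsim D^{-2}|h|$ in absolute value. Hence $r^\circ(z)\lesssim L^{-1}+D^2(\tau|h|)^{-1}$. Since $r\le3D$, $|h|\le2D$ and $\tau\le L$,
\begin{equation}\label{rcirc}
r^\circ(z)\lesssim\frac{D^3}{1+\tau|h|},\qquad \sum_{h\in\Z_L,\ |h|\le2D}\frac1{1+\tau|h|}\lesssim\frac L\tau\log L.
\end{equation}
Similarly, the second bound in \eqref{nondeg} shows that $p_1+p_2=z$ has $O(LD\tau^{-1/2})$ solutions with both frequencies in $J$. The set $J_0$ contains $O(L\kappa')$ lattice points, where $\kappa'=\kappa+L^{-1}\lesssim\theta$. This proves (2). It also gives $r\le r^\circ+O(\theta)$, which proves (1).

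For (3), the solutions with at least two frequencies in $J_0$ number $O(L^2\kappa'^2)$. Those with $k_2\in J_0$ and $k_1,k_3\in J$ number $O(L^2D\kappa'\tau^{-1/2})$. In the remaining case we may assume $k_1,k_2\in J$. Summing $Lr^\circ(z-p_3)$ over $p_3$ gives $O(L^2D^3\tau^{-1}\log L)$. The total is $O(L^2D^3(\tau^{-1}+\kappa^2)\log L)$, as required.

For (4), note that $L^2\sum r^2$ is the fourth power of the $L^4$ norm of the Fourier transform of $1_\Sigma$ on the dual group of $\Z_L\times\Z$. By the triangle inequality we may treat $J_0$ and $J$ separately. The contribution of $J_0$ to $\sum r^2$ is $O(L\kappa'^3)$. That of $J$ is $O(LD^4\tau^{-1}\log L)$, by \eqref{rcirc} and the bound $\sum_jr^\circ(h,j)\le3D$. The second claim follows by Cauchy--Schwarz.
\end{proof}

\subsection{The integral estimate}
For a decoration, let $\ell_v=\sum\zeta\lfloor\tau f(k_e)\rfloor$, summed over the legs of $v$. Then $|\ell_v|\le L^2$, $|\tau\Omega_v-\ell_v|\le2$, and
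\begin{equation}\label{atom}
\sum_{\text{legs of }v}\zeta\,p(k_e)=(0,\ell_v).
\end{equation}
The next bound is standard; compare \cite{DH21,Lu26}.

\begin{lemma}\label{lem:time}
There is a function $\mathcal J$ on $\Z^n$ with $|I(t)|\lesssim\tau^n\mathcal J(\ell)$ and $\sum_{|\ell_v|\le L^2}\mathcal J(\ell)\lesssim(\log L)^n$.
\end{lemma}

\begin{proof}
For $G\in C^1[0,1]$ and $q\in\R$ we can write
\[
\int_0^se^{2\pi iqs'}G(s')\dif s'=\langle q\rangle^{-1}\big(e^{2\pi iqs}G_1(s)+G_0(s)\big),\qquad \|G_0\|_{C^1}+\|G_1\|_{C^1}\lesssim\|G\|_{C^1}.
\]
Indeed, take $G_1=0$ if $|q|\le1$, and integrate by parts otherwise. Rescale time by $\tau$ and apply this to $t_n,\dots,t_1$ in turn. We may take $\mathcal J(\ell)=\sum_{d\in\{0,1\}^{n-1}}\prod_v\langle q_v\rangle^{-1}$, where $q_n=\ell_n$ and $q_v=\ell_v+d_vq_{v+1}$. For each $d$ the map $\ell\mapsto q$ is injective, so the sum over $\ell$ is $O((\log L)^n)$.
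\end{proof}

\section{The Rings}\label{sec:rings}

\subsection{Cutting operation}
Fix a molecule and a decoration. A \emph{pair} at an atom $v\ge1$ is a set of two of its legs with opposite signs. If these legs carry $k_+$ and $k_-$, the \emph{transfer} of the pair is $z=p(k_+)-p(k_-)$ and its \emph{gap} is $k_+-k_-$. By \eqref{atom}, the transfers of complementary pairs add up to $(0,\ell_v)$.

A pair is \emph{soft} if $r(z)>K\theta$. A pair with zero gap has $z=0$, so it is soft. An atom $v\ge1$ is \emph{soft} if it has a soft pair, and \emph{hard} otherwise. In particular, hard atoms have no loops.

At each soft atom we choose a soft pair by a fixed rule, giving priority to a loop. We then cut the atom into two \emph{halves}, namely this pair and its complement. By Lemma \ref{lem:count}(1), both halves have gap at most $\theta^2$ in size. The list of soft atoms and their cuts is the \emph{pattern} of the decoration. The number of patterns is bounded in terms of $n$.

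The cut molecule is a graph whose \emph{nodes} are the root, the hard atoms and the halves. A half keeps the index $v$ of its atom. Let $\cC_0$ be the connected component of the root, and let $\mathfrak h(\cC)$ be the number of hard atoms in a component $\cC$. A \emph{ring} is a component $\cC\ne\cC_0$ with $\mathfrak h(\cC)=0$, that is, a cycle of halves.

Given a selection, call the half of $v$ that contains $\sel_v$ the \emph{receiver}, and the other half the \emph{emitter}.

\begin{lemma}\label{lem:tree}
Let $\cC\ne\cC_0$ be a component, and let $v(\cC)$ be the smallest index of a node in $\cC$. Then $v(\cC)$ is soft, its emitter lies in $\cC$, and its receiver lies in a component that contains a smaller index.
\end{lemma}

\begin{proof}
The selected leg of $v(\cC)$ leads to a smaller index, so the node containing this leg is not in $\cC$. Hence $v(\cC)$ has been cut, and its node in $\cC$ is the other half.
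\end{proof}

The atoms $v(\cC)$ are distinct and do not depend on $\sel$. We call them \emph{tree atoms}, and call the other soft atoms \emph{free}. Each component $\cC\ne\cC_0$ contains exactly one emitter of a tree atom, and $\cC_0$ contains none.

Let $z_v$ be the transfer of the emitter of $v$. In a component, the sum of $\zeta p(k_e)$ over all legs is zero. This expresses $z_{v(\cC)}$ through $\ell$, the free transfers, and the $z_{v(\cC')}$ with $v(\cC')>v(\cC)$. By induction, the transfer of every half has the form
\begin{equation}\label{affine}
\sum_{v\text{ free}}c_vz_v+(0,c).
\end{equation}
The integers $c_v$ depend only on $\Mol$, the pattern and the choice of emitters. The integer $c$ also depends on $\ell$.

\subsection{Cancellation of rings}
A ring is \emph{simple} if it contains exactly one emitter. Suppose that a simple ring is not a loop. By Lemma \ref{lem:tree} its halves have distinct indices, and the emitter has the smallest one. We call the half with the largest index the \emph{pivot}. It is a receiver and both of its bonds lead to smaller indices, so either of its legs may be selected.

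Two selections are \emph{equivalent} if they have the same receivers and differ only in which leg is selected at the pivots.

\begin{lemma}\label{lem:cancel}
Fix $\Mol$, a pattern, and an equivalence class $\mathfrak S$ with $m$ simple rings. Then $|\sel|_+$ is constant on $\mathfrak S$. For every decoration with this pattern,
\[
\Big|\sum_{\sel\in\mathfrak S}\mathfrak w(\sel)\Big|\lesssim\theta^{2m}.
\]
\end{lemma}

\begin{proof}
Follow the selections from the pivot of a ring $\cC$. From a receiver, the path continues inside $\cC$ to a smaller index. It therefore reaches the only emitter, at $v(\cC)$, whichever leg of the pivot is selected. Changing this choice thus changes no atom's destination at the root, and $|\sel|_+$ is unchanged.

Let $k_\pm$ be the frequencies on the legs of a pivot. No other atom can select these two bonds, since the pivot is their endpoint of larger index. Different rings have different bonds. Hence the sum over $\mathfrak S$ factors, and this pivot contributes
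\[
i\nu(k_+)-i\nu(k_-)=O(|k_+-k_-|+L^{-1})=O(\theta^2).
\]
Here we used \eqref{nu} and the uniform Lipschitz bound on $n_0$. A ring that is a loop has weight $\nu-n_0=O(L^{-1})$. All other factors are bounded.
\end{proof}

\section{The Algorithm on Molecules}\label{sec:alg}

\subsection{Counting one component}
\begin{lemma}\label{lem:comp}
Fix $\Mol$, a pattern, $k$, $\ell$, and the transfers of all halves. Consider the decorations of a component $\cC$ that have these data and no soft pair at a hard atom. Their number is at most
\begin{enumerate}
\item $Lr(z)$, if $\cC$ is a ring and $z$ is the transfer of any one of its halves;
\item $(KL\theta)^{\mathfrak h(\cC)+1}$, if $\cC\ne\cC_0$ and $\mathfrak h(\cC)\ge1$;
\item $(KL\theta)^{\mathfrak h(\cC_0)}$, if $\cC=\cC_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
At each node the sum of $\zeta p(k_e)$ is prescribed. In a ring, the labels at one half determine all the others. This gives (1).

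For (2) and (3), let $\Gamma$ be $\cC$, with the root and its bonds deleted in case (3). Its cycle rank is $\mathfrak h(\cC)+1$ in case (2). It is $\mathfrak h(\cC_0)$ in case (3), because a graph with even degrees has no bridge.

We remove the hard atoms from $\Gamma$ one at a time, in any order, and assign labels to the bonds of each atom as it is removed. When $v$ is removed, group its unassigned legs by the connected component of $\Gamma-v$ to which they lead. All other bonds leaving such a component have already been assigned. Summing the equations at its nodes therefore determines $\sum\zeta p(k_e)$ over the group.

A group of $q$ legs has at most $(KL\theta)^{q-1}$ assignments. This is clear for $q=1$. For two legs of opposite signs it holds because $v$ has no soft pair. The other cases are Lemma \ref{lem:count}(2)--(4). Removing $v$ lowers the cycle rank by the sum of $q-1$ over the groups. At the end only paths of halves remain, and their labels are determined.
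\end{proof}

\subsection{Bounds on the moments}
\begin{proof}[Proof of Proposition \ref{prop:couple}]
The case $n=0$ is trivial. For $n\ge1$, split \eqref{formula} according to $\Mol$, the pattern, the class $\mathfrak S$ and $\ell$. Lemma \ref{lem:cancel} shows that the condition $|\sel|_+=j$ respects the classes. Let $\mathfrak D$ be the number of $k$-decorations with the given pattern and $\ell$. We claim that
\begin{equation}\label{maincount}
\theta^{2m}\mathfrak D\lesssim(KL\theta)^n.
\end{equation}

Fix the free transfers. By \eqref{affine} they determine all transfers, so Lemma \ref{lem:comp} applies. A simple ring, together with its factor $\theta^2$, contributes at most $KL\theta$. Any other ring has at least two emitters, so it contains the emitter of a free atom $v$. It contributes at most $L\theta\cdot r(z_v)/\theta$. Each free atom has only one emitter and is therefore used for at most one ring. If there are $n_h$ hard atoms and $n_t$ tree atoms, we obtain
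\begin{equation}\label{freesum}
\theta^{2m}\mathfrak D\le(KL\theta)^{n_h+n_t}\sum_{(z_v)}\ \prod_{v\text{ free}}\max\{1,r(z_v)/\theta\}.
\end{equation}

At least one half of $v$ is soft. Hence
\[
r_v^*:=\max\{r(z_v),\,r((0,\ell_v)-z_v)\}>K\theta.
\]
The factor belonging to $v$ is thus at most $r_v^*/\theta\le(r_v^*/\theta)^2$. By Lemma \ref{lem:count}(4), its sum over $z_v$ is at most $2KL\theta$. Every atom $v\ge1$ is hard, tree or free, so \eqref{maincount} follows.

Now use $B_v\le D^4$ and Lemma \ref{lem:time}. The expression \eqref{formula} is bounded by a constant times
\begin{equation}\label{basic}
\big(\alpha\tau^{2/3}D^4K\log L\big)^n\le\big(\alpha\tau^{2/3}L^{\epsilon/10}\big)^n.
\end{equation}
Take $\tau=T$ and recall that $\alpha T^{2/3}\le L^{-2\epsilon/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:higher}]
Take $\tau=t$. There is now no restriction on $|\sel|_+$. We will improve \eqref{basic} by a factor $L^{\epsilon/10}\theta(1+\tau\kappa^2)$ for fixed $k$, and by $L^{\epsilon/10}\theta$ on average in $k$. This suffices, since for $n\ge3$
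\[
L^{\epsilon/10}\theta\,(\alpha\tau^{2/3}L^{\epsilon/10})^n=\alpha^2\tau L^{3\epsilon/10}(\alpha\tau^{2/3}L^{\epsilon/10})^{n-2}\le L^{-\epsilon/4}\alpha^2\tau.
\]

Call a half \emph{inert} if all $c_v$ vanish in \eqref{affine}. An inert half has zero gap and belongs to a tree atom. The notion does not depend on $\sel$, since exchanging the emitter and receiver of a free atom only changes the sign of its coefficient. Start at the leg $+$ of the root and walk through inert halves for as long as possible. Every bond on this walk carries $k$. There are three cases.

\emph{Case 1: the walk returns to the root.} Then $\cC_0$ consists of the root and at least one inert half. These halves are receivers, because $\cC_0$ contains no emitter of a tree atom. Either leg of the half with the largest index may be selected. The two choices give $in_0(k)-in_0(k)=0$, so this pattern contributes nothing.

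\emph{Case 2: the walk ends at a half that is not inert.} One leg of this half carries $k$. The second coordinate of its transfer is therefore a fixed function of its gap. Choose a free $v$ with $c_v\ne0$ in the expression \eqref{affine} for this transfer. The second coordinate of $z_v$ is then determined by its first coordinate $h$ and by the other free transfers.

By Lemma \ref{lem:count}(1) we have $r_v^*\le K(1+\tau|h|)^{-1}$. So the sum over $z_v$ in \eqref{freesum} is at most
\[
\sum_{|h|\le\theta^2}\frac K{\theta(1+\tau|h|)}\lesssim KL\theta^2\log L.
\]
This gains $\theta\log L$. Averaging over $|k|\le D$ costs only $O(D)$.

\emph{Case 3: the walk ends at a hard atom $v$.} The other root bond cannot end at $v$, since $v$ would then have a pair with zero gap. Delete from $\cC_0$ the root, the walk and $v$. Four bonds leave the remaining graph: three go to $v$, and one goes to the root. Each component of this graph has equally many outgoing legs of each sign. Hence there are at most two components.

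Suppose there are two. One of them is attached only through a pair at $v$. Summing the equations at its nodes shows that the transfer of this pair has the form \eqref{affine}. So does the transfer of the complementary pair, which has a leg carrying $k$. Some coefficient is nonzero, since otherwise the gap would vanish and $v$ would be soft. The argument of Case 2 now applies.

Suppose there is one. Remove $v$ first in the proof of Lemma \ref{lem:comp}. Its three remaining legs form a single group, so Lemma \ref{lem:count}(3) gains $\theta(1+\tau\kappa^2)$. For the average in $k$, we instead regard the root as a half with transfer zero, and count $\cC_0$ as in Lemma \ref{lem:comp}(2). The sum over $k$ then costs $KL\theta$, which after division by $L$ is a gain of $K\theta$.
\end{proof}

\section{The Linearized Equation}\label{sec:lin}

\subsection{Bounds on the iterates}
Let $\Phi_n(t)$ be the derivative of $U^{(n)}(t)$ with respect to the datum, evaluated at the truncated datum. It is a real-linear operator on trigonometric polynomials, and it changes $|k|$ by at most $2nD_0$. Operator norms are taken on $L^2$.

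\begin{proposition}\label{prop:event}
With probability at least $1-L^{-41}$, for all $n\le N$ and $t\le T$,
\begin{equation}\label{event}
\|U^{(n)}(t)\|_\infty\le D_0\rho^n,\qquad \|\Phi_n(t)\Pi_{2D_1}\|\le L^2\rho^n.
\end{equation}
\end{proposition}

\begin{proof}
By translation invariance and Proposition \ref{prop:couple},
\[
\E|U^{(n)}(t,x)|^2=L^{-1}\sum_k\E|a_k^{(n)}(t)|^2\lesssim D_0\rho^{2n}.
\]

Next, let $\xi_k=1_{|k|\le2D_1}g_k'$, where $g'$ is an independent copy of $g$. For real $|b|\le L^{-1/2}$, the datum $a(0)+b\xi$ satisfies \eqref{nu}. The corresponding $a_k^{(n)}(t)$ is a polynomial in $b$ of degree at most $2n+1$, and its mean square is $O(\rho^{2n})$ on this interval. Its derivative at $b=0$ therefore has mean square $O(L\rho^{2n})$. Summing over $k$ and averaging over $g'$, we get
\[
\E\|\Phi_n(t)\Pi_{2D_1}\|_{\rm HS}^2\lesssim L^3\rho^{2n},
\]
where the Hilbert--Schmidt norm is taken over the reals.

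By hypercontractivity, \eqref{event} holds at any fixed $(t,x)$, with a factor $1/2$ to spare, outside a set of probability $O(L^{-A})$ for every $A$. If $|g_k|\le L$ for $|k|\le D_0$, the derivatives in $t$ and $x$ are bounded by a fixed power of $L$. A union bound over a net of polynomial size finishes the proof.
\end{proof}

From now on we assume \eqref{event}. By \eqref{formal}, Bernstein's inequality and induction on $j$, we have $\|\partial_t^jU^{(n)}\|_\infty\lesssim D_0^{6j+1}$ for $n\le N$. Hence
\begin{equation}\label{Vbounds}
\|\partial_t^jMV\|_\infty\lesssim D_0^{6j+2},\qquad \|V\|_{H^s}\lesssim L^{1/2}D_0^{s+1}.
\end{equation}
The residual of $V$ consists of terms whose iterates have total order at least $N$. Thus
\begin{equation}\label{res}
\|\partial_tV-i\cA V-i\alpha\cN(V)\|_2\le L\rho^N.
\end{equation}

\subsection{The stability estimate}
The derivative of $\cN$ is
\[
\cN'(V)w=M\big(2|MV|^2Mw+(MV)^2\,\overline{Mw}\big)-2\mu M^2w.
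\]
It is symmetric with respect to $(\cdot,\cdot)$.

\begin{proposition}\label{prop:lin}
Let $N\ge16/\epsilon$, $R\ge L$ and $t\le T$. If $w=\Pi_Rw$ solves
\begin{equation}\label{lin}
\partial_tw=i\cA w+i\alpha\Pi_R\cN'(V)w+F
\end{equation}
on $[0,t]$, then $\sup_{[0,t]}\|w\|_2\le L^6\mathcal D$, where $\mathcal D=\|w(0)\|_2+\int_0^t\|F\|_2$.
\end{proposition}

\begin{proof}
\emph{Step 1: low frequencies.} Let $\Phi=\sum y^n\Phi_n$ and $\mathcal H=\cA+y\alpha\cN'(U(y))$. Differentiating \eqref{formal} with respect to the datum gives $\dot\Phi=i\mathcal H\Phi$ and $\Phi(0)=1$, as formal series. Since $\mathcal H$ is symmetric, $\Phi^\top i\Phi=i$, where $\top$ is the transpose for $(\cdot,\cdot)$. So $\Psi=-i\Phi^\top i=\sum y^n\Psi_n$ satisfies
\[
\Psi\Phi=1,\qquad \dot\Psi=-\Psi\,i\mathcal H.
\]
The leading coefficient $\Phi_0=e^{it\cA}$ is invertible, so $\Phi\Psi=1$ as well.

Put $\Pi=\Pi_{D_1}$ and $\Pi'=\Pi_{3D_1/2}$. All the operators involved change $|k|$ by $O(D_0)=o(D_1)$. By \eqref{event}, both $\|\Pi'\Phi_n\|$ and $\|\Pi'\Psi_n\|$ are at most $L^2\rho^n$. Let $\tilde\Phi=\sum_{n\le N}\Phi_n$ and $\tilde\Psi=\sum_{n\le N}\Psi_n$. By the formal identities, only terms of total order at least $N$ survive in the next two operators. Hence
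\[
\|\Pi(\tilde\Phi\tilde\Psi-1)\|\lesssim L^4\rho^N,\qquad
\big\|\Pi'\big(\partial_t\tilde\Psi+\tilde\Psi\,i(\cA+\alpha\cN'(V))\big)\big\|\lesssim L^3\rho^N.
\]
Integrate the time derivative of $\Pi'\tilde\Psi w$, using \eqref{lin} and $\Pi'\tilde\Psi\Pi_R=\Pi'\tilde\Psi$. Then apply $\Pi\tilde\Phi=\Pi\tilde\Phi\Pi'$. This gives
\begin{equation}\label{low}
\sup\|\Pi w\|_2\lesssim L^4\mathcal D+L^6\rho^N\sup\|w\|_2.
\end{equation}

\emph{Step 2: decoupling.} We work on the range of $\Pi_R$. Put $\Lambda=\max\{|\nabla|,D_1\}$ and $\tilde\omega=2\pi\Lambda^\sigma$, and define
\[
A_1=2\alpha\Pi_RM|MV|^2M,\qquad A_2=\alpha\Pi_RM(MV)^2M,\qquad A=\tilde\omega+A_1.
\]
Then \eqref{lin} becomes
\begin{equation}\label{lin2}
\partial_tw=i(Aw+A_2\bar w)+\tilde F,\qquad \|\tilde F\|_2\lesssim\|F\|_2+D_1^2\|\Pi w\|_2.
\end{equation}
For a complex-linear operator $Z$, define $\bar Z$ by $\bar Zw=\overline{Z\bar w}$. Call $Z$ \emph{complex symmetric} if $Z^*=\bar Z$. The operator $A$ is self-adjoint, and $A_2$ is complex symmetric.

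Let $\cO^p$ be the class of families $Z(t)$ that shift frequencies by $O(D_0)$ and satisfy
\[
\|\partial_t^jZ\,1_{\xi\le\Lambda<2\xi}\|\lesssim\xi^{p+jc_*}\qquad(\xi\ge D_1,\ j\ge0).
\]
Orders add under composition. A time derivative raises the order by $c_*\le\sigma-c_*$. If $p<0$, then $\|Z\|\lesssim D_1^p$. By \eqref{Vbounds} and $D_0^6\le D_1^{c_*}$, both $A_1$ and $A_2$ belong to $\cO^{\sigma-c_*}$.

The operator $\mathcal I(Y)=\int_0^\infty e^{-s\tilde\omega}Ye^{-s\tilde\omega}\dif s$ solves $\tilde\omega\mathcal I(Y)+\mathcal I(Y)\tilde\omega=Y$. It maps $\cO^p$ to $\cO^{p-\sigma}$ and preserves complex symmetry. Define $Z_0=0$ and
\[
Z_{l+1}=-\mathcal I\big(A_2+A_1Z_l+Z_l\bar A_1+Z_l\bar A_2Z_l+i\dot Z_l\big).
\]
By induction, $Z_l$ is complex symmetric, $Z_l\in\cO^{-c_*}$, and $Z_{l+1}-Z_l\in\cO^{-(l+1)c_*}$. For $Z=Z_l$ we therefore have
\[
\mathcal E:=i(AZ+Z\bar A+Z\bar A_2Z+A_2)-\dot Z=i\tilde\omega(Z_l-Z_{l+1})+i(Z_l-Z_{l+1})\tilde\omega\in\cO^{\sigma-(l+1)c_*}.
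\]
Fix $l$ so large that $\|\mathcal E\|\le L^{-2}$. For large $L$ we also have $\|Z\|\le1/2$.

\emph{Step 3: an almost conserved form.} Put $\tilde w=w-Z\bar w$, $P=1-Z\bar Z$ and $G=A+Z\bar A_2$. Direct computation from \eqref{lin2} gives
\[
\partial_t\tilde w=iG\tilde w+\mathcal E\bar w+\tilde F-Z\overline{\tilde F},\qquad
\dot P=iGP-iPG^*+\mathcal E\bar Z+Z\bar{\mathcal E}.
\]
The form $\langle P^{-1}\tilde w,\tilde w\rangle$ is comparable to $\|w\|_2^2$. The terms containing $G$ cancel in its time derivative, which is therefore $O(L^{-2}\|w\|_2^2+\|\tilde F\|_2\|w\|_2)$. Since $TD_1^2\le L$, Gronwall's inequality yields
\[
\sup\|w\|_2\lesssim\mathcal D+L\sup\|\Pi w\|_2.
\]
Insert \eqref{low} and absorb the last term, using $\rho^N\le L^{-8}$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec:kin}

In this section $\nu=n_0$. We first identify the terms of low order. A molecule of order $1$ has a loop, so $S_1=0$.

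In a molecule of order $2$ without loops, the root legs go to different atoms, and these are joined by three bonds. Suppose that the root leg $+$ goes to atom $1$. There are $8$ such molecules. Atom $1$ must select its bond to the root, which gives the factor $i$. The four choices at atom $2$ add up to $-iW_{n_0}$. The phase is $e^{2\pi i(t_1-t_2)\Omega}$, where $\Omega=f(k_1)-f(k_2)+f(k_3)-f(k)$. The other $8$ molecules give the complex conjugate. Thus
\begin{equation}\label{S2}
S_2(t,k)=\frac t{\Tk}\,\frac1{L^2}\sum_{k_1,k_3}B^2W_{n_0}\,\mathscr F_t(\Omega),\qquad \mathscr F_t(s)=\frac{\sin^2\pi ts}{\pi^2ts^2}.
\end{equation}
Note that $\int\mathscr F_t=1$, and that all frequencies in \eqref{S2} are at most $3D_0$ in size.

\begin{proposition}\label{prop:second}
There is $\delta_1>0$ such that, if $\eta$ is small enough, then for $L^\epsilon\le t\le T$
\[
\sup_k\big|(\Tk/t)S_2(t,k)-\cK(n_0)(k)\big|\lesssim L^{-\delta_1}.
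\]
The number $\delta_1$ depends only on $\sigma,\beta,\epsilon$.
\end{proposition}

\begin{proof}
Write $F=B^2W_{n_0}$. Below, the exponents $C$ depend only on $\sigma$ and $\beta$.

\emph{The case $\sigma>1$.} Let $h_j=k_j-k$. The function $W_{n_0}$ vanishes when $h_1h_3=0$ and has bounded second derivatives. So $|F|\lesssim D_0^8|h_1h_3|$. Moreover,
\[
\Omega^0=-\sigma(\sigma-1)h_1h_3\int_0^1\!\!\int_0^1|k+s_1h_1+s_3h_3|^{\sigma-2}\dif s_1\dif s_3.
\]
It follows that $\cK=0$ and $|\Omega^0|\gtrsim|h_1h_3|/D_0$. Since $|\Omega-\Omega^0|\lesssim\alpha D_0^2$, the same lower bound holds for $|\Omega|$ when $|h_1h_3|>X:=\alpha D_0^4$. There are $O(L^2X\log L)$ lattice points with $0<|h_1h_3|\le X$. Using $\mathscr F_t\le t$ on these and $\mathscr F_t(\Omega)\le t^{-1}\Omega^{-2}$ on the others, we find
\[
(\Tk/t)|S_2|\lesssim D_0^8\big(tX^2\log L+t^{-1}D_0^2\log^2L\big)\lesssim D_0^{17}L^{-\epsilon}.
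\]

\emph{The case $\sigma<1$.} Write $x=k_1$ and $h=k_3-k$, so that $k_2=x+h$. For $0\le a\le\alpha$, define $f_a$ and $\Omega_a$ by replacing $\alpha$ with $a$ in $f$. Then $\Omega_0=\Omega^0$. The proof of \eqref{nondeg} gives
\[
|\partial_x\Omega_a|=|f_a'(x)-f_a'(x+h)|\gtrsim D_0^{-2}|h|.
\]
So $\Omega_a$ is monotone in $x$ on each of the three intervals bounded by $0$ and $-h$. Hence $F\mathscr F_t(\Omega)$ has total variation $O(D_0^Ct)$ in $k_1$ for fixed $k_3$. By symmetry the same holds in $k_3$ for fixed $k_1$. We may therefore replace the normalized sum in \eqref{S2} by the integral, one variable at a time, with error $O(D_0^Ct/L)$.

Introduce the density
\[
G_a[F](h,s)=\sum_{x:\ \Omega_a=s}\frac F{|\partial_x\Omega_a|}.
\]
We must compare $\iint G_\alpha[F](h,s)\mathscr F_t(s)\dif s\dif h$ with $\cK(n_0)(k)=\int G_0[F](h,0)\dif h$. Since $|F|\lesssim D_0^4|h|$, we have $|G_a[F]|\lesssim D_0^6$. For a small $d>0$, the region $|h|\le d$ thus contributes $O(dD_0^6)$ to both.

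For $|h|>d$, write $F=F_1+F_2$ with $F_1=F\cdot(1-\psi(x/d^2))(1-\psi((x+h)/d^2))$. On the support of $F_2$, one of $|x|,|x+h|$ is at most $d^2$ and the other is at least $d/2$. There $|\partial_x\Omega_a|\gtrsim d^{2\sigma-2}$, so $F_2$ contributes $O(D_0^Cd^{2-2\sigma})$.

On the support of $F_1$, the functions $F_1$ and $\Omega_a$ are smooth in $(x,a)$. Their derivatives of order at most two, as well as $|\partial_x\Omega_a|^{-1}$, are $O((D_0/d)^C)$. By the implicit function theorem, $G_a[F_1]$ is bounded and Lipschitz in $(a,s)$, with constant $O((D_0/d)^C)$. Finally, $\int\min\{|s|,1\}\mathscr F_t(s)\dif s\lesssim t^{-1/2}$. The total error is therefore
\[
O\Big(D_0^C\big(t/L+d+d^{2-2\sigma}\big)+(D_0/d)^C\big(\alpha+t^{-1/2}\big)\Big).
\]
Each of $t/L$, $\alpha$ and $t^{-1/2}$ is at most $L^{-\epsilon/2}$. Choose $d=L^{-\epsilon/(8C)}$, and then $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
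The first claim is Proposition \ref{prop:couple}. That proposition also gives
\[
L^{-1}\E|\widehat V(t,k)|^2=n_0(k)+\sum_{n=2}^NS_n(t,k)+O(\rho^N).
\]
All terms are supported in $|k|\lesssim D_0$, so averaging a uniform error costs $O(D_0)$. Since $\rho^N\le L^{-5}$ and $t/\Tk\ge L^{-2}$, Propositions \ref{prop:higher} and \ref{prop:second} prove \eqref{app} and \eqref{err} with $n_0$ in place of $\nin$.

It remains to remove the truncation. Clearly $n_0-\nin=O(L^{-10}\langle k\rangle^{-2})$. Let $\sigma<1$, and let $k^*$ be the largest of $|k|,|k_1|,|k_2|,|k_3|$. For $\phi\in\{n_0,\nin\}$ and every $A$, we have $|W_\phi|\lesssim|h|\langle k^*\rangle^{-A}$. This follows from the mean value theorem when $|h|\le1$. For $|h|>1$ it follows because each triple product has a frequency of size at least $k^*/3$. Also $|\partial_x\Omega^0|\gtrsim|h|\langle k^*\rangle^{-2}$, so the integral in \eqref{WKE} converges. The two integrands agree when $k^*\le D_0/2$. Hence $\cK(n_0)-\cK(\nin)=O(L^{-10}\langle k\rangle^{-2})$.
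\end{proof}

\section{A Polynomial Energy Inequality}\label{sec:energy}

\begin{proof}[Proof of Theorem \ref{thm3}]
Put $w_j=\partial_t^jU$, and let $\cL$ be the symmetric operator
\[
\cL w=\omega w+\alpha\Pi_RM\big(2|MU|^2Mw+(MU)^2\,\overline{Mw}\big).
\]
By \eqref{gal},
\begin{equation}\label{rec}
w_{j+1}=i\omega w_j+i\alpha\Pi_RM\sum_{j_1+j_2+j_3=j}\frac{j!}{j_1!j_2!j_3!}Mw_{j_1}\,\overline{Mw_{j_2}}\,Mw_{j_3}.
\end{equation}
For $j\ge1$ this reads $\partial_tw_j=i(\cL w_j+F_j)$, where $F_j$ collects the terms with $j_1,j_2,j_3<j$.

Each $w_j$ is a finite sum of multilinear expressions in $U$ and $\bar U$. Let $\xi^*$ be an input frequency of largest modulus, and let $\prod'$ run over the other inputs. We claim that the symbols of $w_j$ are $O(\langle\xi^*\rangle^{j\sigma}\prod'\langle\xi\rangle^\beta)$, and that those of $w_j-(i\omega)^jU$ gain a factor $\langle\xi^*\rangle^{-2c_*}$.

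This follows from \eqref{rec} by induction. In the cubic term, we charge to $\xi^*$ the outer $M$ and the $M$ on the factor containing $\xi^*$. The $M$ on each other factor is charged to the largest input of that factor. The power of $\langle\xi^*\rangle$ is then at most $j\sigma+2\beta=(j+1)\sigma-2c_*$.

In $F_j$, some factor not containing $\xi^*$ has $j_i\ge1$. We leave $\sigma$ derivatives on its largest input. Thus the symbols of $F_j$ are $O(\langle\xi^*\rangle^{j\sigma-2c_*}\prod'\langle\xi\rangle^3)$.

Let $P$ denote any fixed polynomial in $\sup_{[0,t]}\|U\|_{H^4}$. Young's convolution inequality gives, for $q\ge0$,
\[
\|w_j\|_{H^q}\le P\|U\|_{H^{q+j\sigma}},\qquad
\|w_j-(i\omega)^jU\|_{H^q}+\|F_j\|_{H^q}\le P\|U\|_{H^{q+j\sigma-2c_*}}.
\]
In particular $\|MU\|_\infty+\|Mw_1\|_\infty\le P$.

Define $\mathcal E_j=(\cL w_j,w_j)$. Since $(\cL w_j,i\cL w_j)=0$, we have $\dot{\mathcal E}_j=(\dot\cL w_j,w_j)+2(\cL w_j,iF_j)$. The operators $\cL-\omega$ and $\dot\cL$ define forms on $H^\beta$ of norm at most $P$. By the bounds above and interpolation,
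\begin{align*}
\big|\mathcal E_j-(2\pi)^{2j+1}\||\nabla|^sU\|_2^2\big|+|\dot{\mathcal E}_j|
&\le P\big(\|U\|_{H^{s-c_*}}^2+\|U\|_{H^s}\|U\|_{H^{s-2c_*}}\big)\\
&\le P\|U\|_2^{2c_*/s}\|U\|_{H^s}^{2-2c_*/s}.
\end{align*}
So $X=\sup_{[0,t]}\|U\|_{H^s}$ satisfies $X^2\lesssim\|U(0)\|_{H^s}^2+P+(1+t)PX^{2-2c_*/s}$. Young's inequality completes the proof.
\end{proof}

\section{Proof of the Main Result: Theorem \ref{thm1}}\label{sec:main}

\subsection{Existence and uniqueness}
Fix $s=(j+\frac12)\sigma\ge12$, depending only on $\sigma$, and assume $\eta(s+1)\le1/4$. Then $\|V\|_{H^s}\lesssim L^{3/4}$ by \eqref{Vbounds}. Let $Q$ be a large number depending only on $\sigma,\beta$, and choose $N\ge16/\epsilon$ with $L\rho^N\le L^{-Q}$.

Put $U_{\rm in}=L^{1/2}u_{\rm in}$. Let $E$ be the event that \eqref{event} holds, $U_{\rm in}$ is smooth, and $\|U_{\rm in}-V(0)\|_{H^s}\le L^{-Q}$. Since $\nin$ is Schwartz, $\E\|U_{\rm in}-V(0)\|_{H^s}^2$ decays faster than every power of $L$. Thus $\mathbf P(E)\ge1-L^{-40}$.

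On $E$, let $U_R$ solve \eqref{gal} with datum $\Pi_RU_{\rm in}$, where $R\ge L$. Put $w=U_R-V$. Suppose that
\begin{equation}\label{boot}
\|w\|_2\le L^{-Q/2},\qquad \|w\|_{H^4}\le1
\end{equation}
on an interval $[0,t]\subset[0,T]$. Both bounds hold strictly at time $0$. Theorem \ref{thm3} gives $\|w\|_{H^s}\le L^{C_2}$ on $[0,t]$, where $C_2$ depends only on $\sigma,\beta$. By interpolation,
\[
\|w\|_{H^2}\le L^{C_2-5Q/12},\qquad \|w\|_{H^{11}}\le L^{C_2-Q/24}.
\]

The difference $w$ solves \eqref{lin}, where $F$ consists of the residual \eqref{res} and the terms at least quadratic in $w$. Since $\beta<1$ and $H^1$ is an algebra,
\[
\|F\|_2\lesssim L^{-Q}+(\|V\|_{H^2}+\|w\|_{H^2})\|w\|_{H^2}^2\lesssim L^{1+2C_2-5Q/6}.
\]
If $Q$ is large enough, Proposition \ref{prop:lin} and the interpolation bound give
\begin{equation}\label{close}
\|w\|_2\le L^{-2Q/3},\qquad \|w\|_{H^{11}}\le L^{-10}.
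\end{equation}
This improves \eqref{boot}. By continuity, \eqref{close} holds on $[0,T]$ for every $R\ge L$.

Theorem \ref{thm3} now bounds $U_R$ in every Sobolev space, uniformly in $R$, and \eqref{gal} bounds $\partial_tU_R$. A subsequence converges to a smooth solution $U$ of \eqref{ren} on $[0,T]$, and $U-V$ satisfies \eqref{close}. With \eqref{event} and Bernstein's inequality, this gives
\[
\|u\|_{H^{10}}\lesssim D_0^{11},\qquad \sum_{j\le2}\|\partial_x^ju\|_\infty\lesssim L^{-1/2}D_0^3.
\]
These are the bounds in (1).

For uniqueness, the difference $w$ of two smooth solutions solves $\partial_tw=i\cL w$. Here $\cL w=\omega w+M(b_1Mw+b_2\overline{Mw})$, with $b_1,b_2$ smooth and $b_1$ real. Since $\beta<\sigma/2$, the form $(\cL w,w)+C\|w\|_2^2$ is comparable to $\|w\|_{H^{\sigma/2}}^2$ for large $C$. Its time derivative is $O(\|w\|_{H^\beta}^2)$, with a constant depending on the two solutions. Gronwall's inequality gives $w=0$.

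\subsection{The kinetic approximation}
On $E$, \eqref{close} and Cauchy--Schwarz give
\[
\sum_k\Big||\widehat u(t,k)|^2-L^{-1}|\widehat V(t,k)|^2\Big|\le\|U-V\|_2\big(\|U\|_2+\|V\|_2\big)\le L^{-9}.
\]
By hypercontractivity and Proposition \ref{prop:couple},
\[
\E\big[1_{E^c}\|V(t)\|_2^2\big]\lesssim\mathbf P(E^c)^{1/2}\,\E\|V(t)\|_2^2\lesssim L^{-18}.
\]
Both errors are negligible compared with $t/\Tk\ge L^{-2}$. Part (2) now follows from Theorem \ref{thm2}, after decreasing $\delta$. \qed

\begin{thebibliography}{BGHS21}

\bibitem[BGHS21]{BGHS21} T. Buckmaster, P. Germain, Z. Hani and J. Shatah, \emph{Onset of the wave turbulence description of the longtime behavior of the nonlinear Schr\"odinger equation}, Invent. Math. 225 (2021).

\bibitem[CG25]{CG25} C. Collot and P. Germain, \emph{On the derivation of the homogeneous kinetic wave equation}, Comm. Pure Appl. Math. 78 (2025).

\bibitem[DH21]{DH21} Y. Deng and Z. Hani, \emph{On the derivation of the wave kinetic equation for NLS}, Forum Math. Pi 9 (2021), e6.

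\bibitem[DH23a]{DH23a} Y. Deng and Z. Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023).

\bibitem[DH23b]{DH23b} Y. Deng and Z. Hani, \emph{Derivation of the wave kinetic equation: full range of scaling laws}, arXiv:2301.07063.

\bibitem[DIP22]{DIP22} Y. Deng, A. D. Ionescu and F. Pusateri, \emph{On the wave turbulence theory of 2D gravity waves, I: deterministic energy estimates}, arXiv:2211.10826.

\bibitem[DIP25]{DIP25} Y. Deng, A. D. Ionescu and F. Pusateri, \emph{On the wave turbulence theory of 2D gravity waves, II: propagation of randomness}, arXiv:2504.14304.

\bibitem[Jan97]{Jan97} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem[LS11]{LS11} J. Lukkarinen and H. Spohn, \emph{Weakly nonlinear Schr\"odinger equation with random initial data}, Invent. Math. 183 (2011).

\bibitem[L\"u26]{Lu26} H. L\"u, \emph{The wave kinetic theory for quasilinear MMT equation}, arXiv:2608.22710.

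\bibitem[MMT97]{MMT97} A. J. Majda, D. W. McLaughlin and E. G. Tabak, \emph{A one-dimensional model for dispersive wave turbulence}, J. Nonlinear Sci. 7 (1997).

\bibitem[MSR73]{MSR73} P. C. Martin, E. D. Siggia and H. A. Rose, \emph{Statistical dynamics of classical systems}, Phys. Rev. A 8 (1973).

\bibitem[NM98]{NM98} A. Neumayr and W. Metzner, \emph{Fermion loops, loop cancellation, and density correlations in two-dimensional Fermi systems}, Phys. Rev. B 58 (1998).

\bibitem[PPW26]{PPW26} M. Panthee, J. Patterson and Y. Wang, \emph{Unconditional well-posedness for the MMT equation on the torus}, arXiv:2606.28290.

\bibitem[PTV17]{PTV17} F. Planchon, N. Tzvetkov and N. Visciglia, \emph{On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds}, Anal. PDE 10 (2017).

\bibitem[RSSS23]{RSSS23} V. Rosenhaus, D. Schubring, M. S. J. Shuvo and M. Smolkin, \emph{Loop diagrams in the kinetic theory of waves}, arXiv:2308.00740.

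\bibitem[Tay75]{Tay75} M. E. Taylor, \emph{Reflection of singularities of solutions to systems of differential equations}, Comm. Pure Appl. Math. 28 (1975).

\bibitem[Vas25]{Vas25} K. D. Vassilev, \emph{One-dimensional wave kinetic theory}, Comm. Math. Phys. 406 (2025), 293.

\bibitem[VW26]{VW26} K. D. Vassilev and B. Wu, \emph{Rigorous derivation of the wave kinetic equation for full $\beta$-FPUT system}, arXiv:2605.19308.

\bibitem[Wu25]{Wu25} B. Wu, \emph{Rigorous derivation of the wave kinetic equation for $\beta$-FPUT system}, arXiv:2506.02948.

\end{thebibliography}

\end{document}
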